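# Quadratically many empty pentagons and empty monochromatic triangles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every set of n points in general position in the plane spans Ω(n²) empty convex pentagons. We also prove that it spans at least (1+ε)n² − O(n) empty triangles, answering a question of Bárány and Károlyi. Finally, every 2-colouring of the set has Ω(n²) empty monochromatic triangles, as conjectured by Aichholzer et al. Both Ω(n²) bounds have the optimal order. The best previous bounds were Ω(n^{20/11}) and Ω(n^{4/3}), respectively.

## 1. Introduction

Let P be a set of n points in the plane, no three collinear. A *k-hole* is a convex k-gon with vertices in P and no point of P inside. Let X_k be the number of k-holes of P, and let h_k(n) be its minimum over all such P.

**Previous results.** Harborth [8] proved that any 10 points span a 5-hole, so h₅(n) ≥ ⌊n/10⌋. Bárány and Valtr [6] showed that h₅(n) ≤ (1.0207+o(1))n², and it is a long-standing conjecture that h₅(n) = Θ(n²). The first superlinear bound, Ω(n log^{4/5} n), is due to Aichholzer et al. [1]. The best known bound is Ω(n^{20/11}), by Astudillo-Marbán and Solé-Pi [3]. Nicolás [10] independently obtained Ω(n^{3/2}).

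Bárány and Füredi [4] proved h₃(n) ≥ (1−o(1))n². Bárány and Károlyi [5] asked whether h₃(n) ≥ (1+ε)n² for some ε > 0 and all large n. The best known bounds for triangles and quadrilaterals are h₃(n) ≥ n² + Ω(n log^{2/3} n) and h₄(n) ≥ n²/2 + Ω(n log^{3/4} n) [1].

For 2-coloured sets, Aichholzer et al. [2] found Ω(n^{5/4}) empty monochromatic triangles and conjectured Ω(n²). The best known bound is Ω(n^{4/3}), by Pach and Tóth [11].

**New results.** We settle all three problems. We do not optimise the constants.

**Theorem 1.** Let ε = 10⁻¹¹. For n ≥ 10⁶ we have h₅(n) ≥ εn². Hence h₅(n) = Θ(n²).

**Theorem 2.** For the same ε and n,

h₃(n) ≥ (1+ε)n² − 5n and h₄(n) ≥ (1/2+ε)n² − 7n/2.

**Theorem 3.** Every 2-coloured set of n points in general position spans at least 10⁻¹⁰n² − n empty monochromatic triangles.

Theorem 3 has the optimal order because h₃(n) = O(n²) [4].

**Method.** We start from the observation behind Heule and Scheucher's proof that any 30 points span a 6-hole [9, §4.1]. To certify a hole, one needs only a convex polygon whose central triangle is empty, since the remaining "ears" can be shrunk. They use these certificates to obtain an efficient SAT encoding. We count the certificates instead. Ear shrinking is also used in [3, 10].

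Empty triangles that do not certify a pentagon have their apexes on certain convex chains, the *C-sets* of Nicolás [10]. Our main new tool, Proposition 8, bounds the total length of the long chains by a local statistic of the angular orders of P. All three theorems rest on it. The only external result used in the lower bounds is Harborth's theorem.

## 2. Preliminaries

We may assume n ≥ 10⁶ throughout, since Theorem 3 is trivial for smaller n. After a small perturbation preserving all orientations, no two lines spanned by P are parallel and none is vertical. We write s₊ = max(s,0).

### Ears and flags

**Lemma 4 (ear shrinking, cf. [9]).** Let Q be a convex polygon with vertices in P. Suppose that deleting some pairwise non-adjacent vertices, called ears, leaves a hole. Then the ears can be replaced by points of P∩Q so that Q becomes a hole with the same number of vertices.

*Proof.* Replace an ear q with neighbours a, b by the point q′ ∈ P∖{a,b} of the closed triangle aqb that is nearest to the line ab. The triangle aq′b is empty, and the interior angles at a and b do not increase. ∎

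A *flag* (c;uv) is an empty triangle cuv with a distinguished *apex* c and an unordered *base* uv. It is *extendable* if there is a 5-hole with vertices c,q,u,v,r in cyclic order. Let **T** be the number of extendable flags. Clearly

T ≤ 5X₅. (1)

Lemma 4 gives the following criterion, whose hypotheses make cquvr a convex pentagon with an empty central triangle.

**(E)** Suppose that q,u,v,r appear in this order within an angle less than π at c, that cuv is empty, and that q and r lie on the same side of the line uv as c. Then (c;uv) is extendable.

### Charts

Suppose that some points lie in an open half-plane bounded by a line through c. Choose coordinates in which c is the origin and the half-plane is y < 0, and apply the projective map (x,y) ↦ (−x/y, −1/y). We call the result a *chart at c*; compare [9, Lemma 1]. It preserves convexity, and it has these properties:

- The counterclockwise order around c becomes the left-to-right order.
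- The side of a line uv that contains c becomes the side above the line.
- The triangle cuv becomes the region vertically above the segment uv.

We call uv *visible* if cuv is empty.

### Chains

For an ordered pair e = (a,b) of distinct points of P, let H(e) be the open half-plane to the left of the directed line ab. Put K(e) = conv(P∩H(e)). The *height* g_e is the signed distance from the line ab, positive on H(e).

Let Γ(e) be the set of points c ∈ P∩H(e) such that some line through c has a and b strictly on one side and all other points of P∩H(e) strictly on the other. If P∩H(e) is nonempty, then the following hold.

**(C1)** Γ(e) is the vertex set of a path on the boundary of K(e). Its edges are those edges of K(e) that have a and b strictly on their outer side. The lowest vertex of K(e) splits this path into two *branches*, possibly trivial. Along each branch the height strictly increases.

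Indeed, consider the outer normals whose supporting line has a and b strictly outside. They form an open interval of directions, of length at most π, containing −∇g_e. Rotating the normal from −∇g_e in either sense traces out a branch.

**(C2)** For c ∈ Γ(e), the vertices on one side of c along the path lie to the left of both directed lines ac and bc. Those on the other side lie to the right of both.

This holds because a and b lie on the outer side of every edge of the path. So the rays from a and from b to a point moving along the path rotate monotonically, in the same sense.

**(C3)** The point z ∈ P∩H(e) minimising ∠baz belongs to Γ(e), and so does the point minimising ∠abz.

To see this, rotate the line az, respectively bz, slightly about z.

**Lemma 5 ([10, Theorem 1]).** Let e = (a,b). If c ∈ H(e) and (c;ab) is a non-extendable flag, then c ∈ Γ(e).

*Proof.* We may assume that P∩H(e) has points other than c. Measure the angle θ at c starting from the ray ca and turning away from b, so that π < θ(b) < 2π. Since abc is empty, all other points of P∩H(e) satisfy 0 < θ < θ(b). Let q and r be those with the smallest and largest θ.

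If θ(r) − θ(q) > π, then (E) applies to q,a,b,r, a contradiction. Otherwise there is a φ with

max(0, θ(r)−π) < φ < min(θ(q), θ(b)−π).

The line through c in direction φ gives the required separation. ∎

Two ordered pairs e = (a,b) and f = (c,d) *face* each other if

c,d ∈ H(e), a,b ∈ H(f), and P∩H(e)∩H(f) = ∅.

In that case abcd is a 4-hole. The pairs facing e are exactly the edges of Γ(e), oriented clockwise around K(e). It will be important that facing is a **symmetric** relation. When we say that two opposite sides of a 4-hole face each other, we orient them counterclockwise around the hole.

Finally, let (c,x) be an ordered pair of points of P, and let u and v be the two neighbours of x in the cyclic order of P∖{c} around c. We call (c,x) *reflex* if x lies inside the triangle cuv.

## 3. The chain inequality

A *rising path* for e is a sequence of consecutive vertices of one branch of Γ(e), listed by increasing height. It runs either clockwise or counterclockwise around K(e).

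**Lemma 6.** If c₀,c₁,…,c_{j+1} is a rising path for e and j ≥ 2, then (c₀,c_j) is not reflex.

*Proof.* The neighbours u,v of c_j around c₀ lie in the closed cone with apex c₀ spanned by c_{j−1} and c_{j+1}. On this cone g_e ≥ g_e(c₀) > 0. Hence c₀,u,v ∈ K(e). Since c_j is a vertex of K(e), it is not inside the triangle c₀uv. ∎

The next lemma shows that different chains rarely produce the same non-reflex pair.

**Lemma 7.** Let c,d,…,x,y be a rising path for e, and let c,d′,…,x,y′ be a rising path for e′, with d ≠ x and d′ ≠ x. If the two paths run in the same sense, then d = d′.

*Proof.* Write K, K′, g, g′ for the two hulls and height functions. By symmetry, assume that both paths run clockwise. Put c at the origin and x on the positive horizontal axis. Then d and d′ lie above the axis, and y and y′ lie below it. Suppose that d ≠ d′, say ∠xcd > ∠xcd′.

*Step 1: g′(d) ≤ 0.* The line cd′ supports K′, and d lies strictly on its outer side. So d ∉ K′. As d ∈ P, this gives g′(d) ≤ 0.

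*Step 2: y = y′.* The points c,d,x,y are vertices of K in this order, so the segments cx and dy cross. At the crossing point g′ > 0. Step 1 now gives g′(y) > 0, so y ∈ K′. Hence y lies weakly to the right of the directed line xy′.

Both y and y′ lie below the axis, so y′−x is a nonnegative combination of y−x and x−c. The function g increases along both of these vectors. Thus g(y′) > 0 and y′ ∈ K. Hence y′ also lies weakly to the right of the directed line xy. So x,y,y′ are collinear, and y = y′.

*Step 3: a contradiction.* The function g′ decreases along d−c and increases along x−c. So it is constant along some positive combination w of these vectors. The vector w points upwards, and g increases along w.

Write w = α(x−c) + β(y−x). Since w points upwards, β < 0. Since g′ is constant along w and increases along x−c and y−x, we get α > 0.

Let φ be an affine function that vanishes on the line xy and is negative at c. Then φ ≤ 0 on K. Also φ increases along w, because α > 0.

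By Step 1, the segment cd contains a point s with g′(s) = 0. As s ∈ K, we have g(s) > 0 and φ(s) ≤ 0. Let a′ be an endpoint of e′. Then g′(a′) = 0, so a′ = s + τw for some real τ. Since xy is an edge of Γ(e′), we have φ(a′) > 0, and therefore τ > 0.

It follows that g(a′) > g(s) > 0. As a′ ∈ P, we conclude that a′ ∈ K. This contradicts φ(a′) > 0. ∎

Now colour P arbitrarily, with any number of colours. Call a pair *mixed* if its two points have different colours. For a mixed ordered pair e, let deg(e) be the number of mixed ordered pairs facing e. Let **ν** be the number of mixed ordered pairs that are not reflex.

**Proposition 8 (chain inequality).**

Σ_{e mixed} (deg(e) − 10)₊ ≤ 32ν.

*Proof.* All pairs denoted e or f in this proof are mixed. If e and f face each other, consider the rising path for e that starts with the edge f and continues to the end of its branch. Let r(e,f) be the number of mixed edges on this path. Since there are two branches,

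for each e and s, at most 2s pairs f satisfy r(e,f) ≤ s. (2)

Put ρ(f) = max_e r(e,f), with ρ(f) = 0 if no e faces f. Let Z be the set of facing pairs (e,f) with r(e,f) ≥ 6. By (2) with s = 5, the sum in the proposition is at most |Z|.

Take an unordered pair {e,f} arising from Z, and name its members so that ρ(e) ≥ ρ(f). Then ρ(e) ≥ 6. Since facing is symmetric, r(e,f) is defined, and r(e,f) ≤ ρ(f) ≤ ρ(e). By (2), a given e plays this role for at most 2ρ(e) unordered pairs. Therefore

|Z| ≤ 4 Σ_{ρ(e)≥6} ρ(e). (3)

Now fix f with ρ(f) ≥ 6. Choose a rising path c₀,c₁,…,c_m that starts with the edge f and has ρ(f) mixed edges. At least ρ(f)−3 of these edges lie on the subpath c₂,…,c_{m−1}. Each of them has an endpoint whose colour differs from that of c₀. So (c₀,c_j) is mixed for at least (ρ(f)−3)/2 ≥ ρ(f)/4 indices j with 2 ≤ j ≤ m−1. By Lemma 6, none of these pairs is reflex.

By Lemma 7, the pair (c₀,c_j) and the sense of the path determine c₁, and hence f with its orientation. So each non-reflex pair is obtained from at most two pairs f. Thus Σ_{ρ(f)≥6} ρ(f)/4 ≤ 2ν. Together with (3), this gives |Z| ≤ 32ν. ∎

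## 4. Empty pentagons

By (1), Theorem 1 follows from the next statement.

**Proposition 9.** T ≥ 5εn².

In this section every point has its own colour. So ν counts all non-reflex ordered pairs, and deg(e) is the number of edges of Γ(e). Put N = n(n−1) and D = 20000.

### Deep flags, marked flags and windows

Given a flag (c;uv), let e be the orientation of uv with c ∈ H(e). The flag is *deep* if c ∈ Γ(e) and the path Γ(e) has at least D vertices on each side of c. A given e has at most (deg(e)−10)₊ deep flags. By Proposition 8,

the number of deep flags is at most 32ν. (4)

An unordered pair is *pentagonal* if it is a side or a diagonal of a 5-hole. Every pentagonal pair is a side of the triangle of some extendable flag, so there are at most 3T of them.

A flag is *marked* if it is extendable, or if its base is pentagonal and it is not deep. By Lemma 5, each base carries at most 4D flags that are neither extendable nor deep. So there are at most (12D+1)T marked flags.

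The *window* of an ordered pair (c,x) consists of the 31 points x₋₁₀,…,x₂₀ that are consecutive in counterclockwise order around c, with x₀ = x. Let W be the closed sector at c running from x₋₁₀ to x₂₀, and let −W be its reflection in c. The window is *clean* if:

1. the angle of W is less than π;
2. W∪(−W) contains fewer than D points of P∖{c};
3. no marked flag has apex c and both base points in the window.

Let U be the number of windows that are not clean. For a fixed c, the angles of the sectors W sum to 60π, so at most 60 windows violate condition 1. If a window satisfies condition 1 but violates condition 2, then −W contains at least D−31 points other than c. Each such point lies in −W for at most 30 windows at c. Finally, each marked flag spoils at most 30 windows. Hence

U ≤ 60n + 30N/(D−31) + 30(12D+1)T. (5)

In the next two lemmas we work in a chart at c containing the window. Since W is convex, every hole of the set consisting of c and the window is a hole of P.

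**Lemma 10.** Any ten consecutive points of a clean window contain the base of a deep flag with apex c.

*Proof.* By condition 3, it suffices to find a visible pentagonal pair among the ten points z₁,…,z₁₀. We use the selection argument of [3, §2].

Again by condition 3, no 5-hole consists of c and four window points. So Harborth's theorem, applied to {c,z₁,…,z₉}, gives a 5-hole among z₁,…,z₉. Consecutive points form a visible pair, so we are done unless the vertex set of this hole is {z₁,z₃,z₅,z₇,z₉}. Likewise we may assume that {z₂,z₄,z₆,z₈,z₁₀} spans a 5-hole.

If some pair z_i z_{i+2} is visible, we are done. Otherwise each z_{i+1} lies above the segment z_i z_{i+2}. Then z₁,…,z₅ span a 5-hole, and z₁z₂ is visible. ∎

**Lemma 11.** If the window of (c,x) is clean, then (c,x) is reflex.

*Proof.* Call a pair uv of window points *deep* if (c;uv) is a deep flag.

*Step 1: deep pairs are upper hull edges.* Let uv be deep, with u before v. Take c as the origin of the original plane. By (C2), the open cone spanned by v and −u contains at least D points of P on c's side of the line uv. By condition 2, one of them, say R, lies outside W∪(−W). So the window followed by R lies within an angle less than π at c. Symmetrically, there is a point L on c's side of uv such that L followed by the window lies within an angle less than π.

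Suppose that a window point w lies above the line uv. Since uv is visible, w comes before u or after v. Applying (E) to w,u,v,R or to L,u,v,w contradicts condition 3. So uv is an edge of the upper convex hull of the window. This hull does not depend on the choice of chart. By condition 3, it follows that

every visible pentagonal pair in the window is an upper hull edge. (6)

If x is a vertex of the upper hull, then (c,x) is reflex. Suppose that it is not. Number the upper hull vertices …,t₋₁,t₀,t₁,… from left to right, so that x lies between t₀ and t₁. Let S_i be the set of window points strictly between t_i and t_{i+1} in the left-to-right order. Thus x ∈ S₀.

Apply Lemma 10 to x₋₁₀,…,x₋₁, to x₁,…,x₁₀, and to x₁₁,…,x₂₀. This gives three disjoint deep hull edges. The first is t_α t_{α+1} with α ≤ −1, and the last is t_β t_{β+1} with β ≥ 3.

*Step 2: if −1 ≤ j ≤ i < k ≤ 3, then S_i lies below both lines t_j t_{i+1} and t_i t_k.* Take the point R that Step 1 provides for t_α t_{α+1}, and use a chart containing the window and R.

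Suppose that a point of S_i lies above the line t_j t_{i+1}. Choose u ∈ S_i minimising the slope of u t_{i+1}. Then u t_{i+1} is visible, t_i lies above its line, and

slope(u t_{i+1}) < slope(t_j t_{i+1}) ≤ slope(t_α t_{α+1}).

The point t_{i+1} lies on or below the line t_α t_{α+1}. The point R lies above that line and to the right of t_{i+1}. Hence R lies above the line u t_{i+1}. Applying (E) to t_i,u,t_{i+1},R contradicts condition 3. The claim about t_i t_k is the mirror image, using the point L for t_β t_{β+1}.

*Step 3: a contradiction to (6).* We find a visible pentagonal pair with an endpoint that is not an upper hull vertex.

Suppose first that S₁ = ∅. Choose u ∈ S₀∪S₂ maximising the slope of t₀u. By Step 2, u lies below the segment t₀t₃, so t₀t₁t₂t₃u is a convex pentagon. It lies on or above the line t₀u, while all other points of S₀∪S₂ lie below that line. So it is a 5-hole. If u ∈ S₀, then t₀u is visible. If u ∈ S₂, then ut₃ is visible. Either case contradicts (6).

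Suppose now that S₁ ≠ ∅. Let uv be the edge of the upper hull of S₀∪S₁ with u ∈ S₀ and v ∈ S₁. Then t₁ lies above the line uv, and ut₁ is visible.

By Step 2, u lies below the segments t₀t₂ and t₀t₃, and v lies below the segment t₋₁t₂. So each of the pairs {t₀,t₂}, {t₀,t₃}, {t₋₁,t₂} has a member above the line uv. Consequently one of the triples

(t₀,t₁,t₂), (t₋₁,t₀,t₁), (t₁,t₂,t₃)

lies entirely above this line. Together with u and v, it spans a convex pentagon.

No point of S₀∪S₁ lies above the line uv. So in the first case the pentagon is a hole. In the other two cases, deleting the ear t₋₁, respectively t₃, leaves a 4-hole, and Lemma 4 applies. In every case ut₁ is pentagonal, contradicting (6). ∎

*Proof of Proposition 9.* Lemma 11 gives ν ≤ U. Apply Lemma 10 to the points x₁,…,x₁₀ of each clean window. Each deep flag is obtained at most 9 times, so (4) gives

(N−U)/9 ≤ 32ν ≤ 32U.

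Thus U ≥ N/289. By (5) and n ≥ 10⁶,

7200030·T ≥ (1/289 − 30/19969)N − 60n ≥ 0.0018n².

Hence T ≥ 2·10⁻¹⁰n² ≥ 5εn². This proves Proposition 9 and Theorem 1. ∎

## 5. Empty triangles and quadrilaterals

Following García [7], call a flag *generated* if it extends to a 5-hole whose leftmost vertex is the apex of the flag. Let G be the number of generated flags. For z ∈ P, let P_z be the set of points of P to the right of z. We view P_z in a chart at z.

**Lemma 12.** T ≤ 5G.

*Proof.* For each extendable flag, choose an extending 5-hole whose leftmost vertex z is as far to the right as possible. Write its vertices as z,a,b,c,d in counterclockwise order. In the chart at z, the points a,b,c,d run from left to right, and the slopes of ab, bc, cd increase. The flag has one of the five types

(z;bc), (c;za), (a;cd), (b;dz), (d;ab).

We show that each type occurs at most G times. This is clear for the first type. The last two are mirror images of the second and third, so consider (c;za) and (a;cd).

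Among the points of P_z strictly between a and c in the chart order, let b* minimise the slope of b\*c. Since ac is visible,

slope(ac) < slope(b\*c) ≤ slope(bc) < slope(cd).

All other points between a and c lie below the line b\*c. So z,a,b\*,c,d span a 5-hole, and the flag (z;b\*c) is generated. This flag determines a: it is the last point before b* that lies above the line b\*c. This settles the type (c;za).

For the type (a;cd), it remains to show that z, a and c determine d. Suppose that two flags (a;cd) and (a;cd′) of this type have the same z, with d before d′. Since cd′ is visible, d lies below it. Hence a,b\*,c,d,d′ is a convex pentagon with vertices in P_z, and its triangle acd is empty. By Lemma 4, the flag (a;cd) extends to a 5-hole within P_z. This contradicts the choice of z. ∎

*Proof of Theorem 2.* Proposition 9 and Lemma 12 give G ≥ εn². The rest is García's count [7], which we include for completeness. Put

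B = Σ_z (|P_z|−1)₊ = (n−1)(n−2)/2.

The empty triangles with leftmost vertex z correspond to the visible pairs uv in P_z, where u comes before v in the chart. Say that uv has *type I* if no point before v lies above the line uv. Say that it has *type II* if no point after u lies above that line. Pairs of either type are visible, and the base of a generated flag has neither type.

Every v other than the first point is the right end of exactly one pair of type I. Summing over z, there are B pairs of type I, and likewise B of type II.

A pair has both types exactly when it is an edge of conv(P_z) seen from z. The corresponding triangles zuv, over all z, form a triangulation of P, so there are at most 2n of them. Therefore

X₃ ≥ 2B − 2n + G ≥ (1+ε)n² − 5n.

Exactly B of the visible pairs are consecutive in their chart. For any other visible pair uv, let w be the point between u and v that is vertically closest to the segment uv. Then zuwv is a 4-hole, and these 4-holes are distinct. Hence

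X₄ ≥ X₃ − B ≥ B − 2n + G ≥ (1/2+ε)n² − 7n/2. ∎

## 6. Empty monochromatic triangles

Now let P be coloured red and blue. Let M be its number of empty monochromatic triangles, and put **μ = M + n**. The terms "mixed", deg and ν refer to this colouring.

A *gap at a* is a pair of points u,v such that v is the counterclockwise successor of u around a. Gaps at different points are counted separately. The *base* of the gap is {u,v}. The gap is *pure* if u and v have the same colour, and *wide* if its angle exceeds π. There is at most one wide gap at each point. If the gap is not wide, then auv is empty.

The first lemma is a variant of the discrepancy arguments in [2, 11].

**Lemma 13.** A 2-coloured set of m ≥ 3 points with M′ empty monochromatic triangles has at most 6M′ + 3m pure gaps.

*Proof.* Suppose that there are r red and b blue points. Let A count the pure gaps whose base has the colour of the centre a, and let A′ count the other pure gaps. Then A ≤ 3M′ + m.

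In a cyclic red–blue sequence, the number of red–red adjacencies minus the number of blue–blue adjacencies equals the number of red terms minus the number of blue terms. Summing over all centres gives

A − A′ = r(r−1−b) + b(b−1−r) = (r−b)² − m ≥ −m.

So A + A′ ≤ 2A + m ≤ 6M′ + 3m. ∎

**Lemma 14.** ν ≤ 15μ.

*Proof.* Let (a,x) be mixed and not reflex, and let u,v be the neighbours of x around a. By Lemma 13, in at most 12M + 6n cases one of u,v has the colour of x. In at most 4n cases the angle from u through x to v exceeds π, since these angles sum to 4π around each a.

In every other case, auv is an empty monochromatic triangle, and the flag (a;uv) determines x. There are at most 3M such cases. In total, ν ≤ 15M + 10n. ∎

**Lemma 15.** Given p,w,q ∈ P, there is at most one 5-hole with vertices p,w,s,q,t in cyclic order such that the sides ps and qt of the 4-hole psqt face each other.

*Proof.* Let (s,t) and (s′,t′) be two choices. Both pentagons have the orientation of the triple p,w,q, which we may take to be counterclockwise.

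Suppose that ∠pqt′ < ∠pqt. Then t′ ∈ H(q,t). Moreover,

∠t′pq + ∠qps < ∠t′pq + ∠qpw < π,

so t′ ∈ H(p,s). This is impossible, because (p,s) faces (q,t). By symmetry, t = t′.

Now if ∠qps′ < ∠qps, then s′ ∈ H(p,s)∩H(q,t), which is again impossible. By symmetry, s = s′. ∎

The next lemma says that when μ is small, the gaps cannot concentrate on a few bases.

**Lemma 16.** For any set S of unordered pairs of P, at most 40|S| + 1008μ gaps have their base in S.

*Proof.* Discard all pure gaps and all wide gaps. There are at most 6M + 4n of them.

Write the base of a remaining gap at a as {c,x}, where x has the colour of a and c has the other colour. Let e₁ be the orientation of ac with x ∈ H(e₁). Then x minimises ∠cax over P∩H(e₁). Let y minimise ∠acy over the same set. By (C3), both x and y lie on Γ(e₁). We discard three more classes of gaps.

*(i) Gaps with x = y.* Here {a,x} is the base of a pure gap at c. Each pure gap arises in this way at most twice, so this class has at most 12M + 6n members.

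For every gap that remains, Γ(e₁) has an edge xz. Then acxz is a 4-hole whose sides ac and xz face each other.

*(ii) Gaps for which z has the colour of a.* Here axz is an empty monochromatic triangle. The ordered triple (a,x,z) determines c, which is the neighbour of x around a in the direction away from z. So this class has at most 6M members.

For every gap that remains, the colours alternate around acxz.

*(iii) Gaps for which the sides cx and za do not face each other.* Here some point of P lies in the intersection of the two inner open half-planes of these sides. The segments ac and xz cut this convex region into the empty quadrilateral and two end pieces. A point in an end piece forms a convex pentagon with a,c,x,z. By Lemma 4, there is a 5-hole consisting of acxz and an ear w attached to the side ac or to the side xz.

One diagonal pq of acxz has both ends of the colour of w. Let p be the end that lies on the side carrying the ear. Then pwq is an empty monochromatic triangle. By Lemma 15, the ordered triple (p,w,q) determines the quadrilateral and its pair of sides {ac,xz}. There are then at most four choices for a, and each determines c and x. So this class has at most 24M members.

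In total we have discarded at most 48M + 10n ≤ 48μ gaps.

For a gap that remains, let e be the orientation of cx with a ∈ H(e). Then e is mixed, and a is an endpoint of a mixed pair facing e. Thus each e accounts for at most

2·deg(e) ≤ 20 + 2(deg(e)−10)₊

remaining gaps. Each member of S has two orientations. By Proposition 8 and Lemma 14, at most 40|S| + 64ν ≤ 40|S| + 960μ remaining gaps have their base in S. ∎

*Proof of Theorem 3.* Suppose that μ ≤ 10⁻¹⁰n². In particular n ≥ 10¹⁰.

Number the points p₁,…,p_n from left to right. The *length* of a gap with base {p_i,p_j} is |i−j|. At most λn pairs have index difference at most λ. So Lemma 16 shows that

at most 40λn + 1008μ gaps have length at most λ. (7)

For each a ∈ P, list the points to the right of a in counterclockwise order. Consecutive terms of this list form gaps at a. Altogether there are (n−1)(n−2)/2 ≥ 0.49n² such gaps. By (7) with λ = n/200, at least n²/4 of them are longer than n/200. Their total length is therefore at least n³/800.

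A *peak* is an interior term of one of these lists whose index exceeds the indices of both neighbours. A list with k peaks splits into at most 2k+2 monotone runs, and each run has total length less than n. So the lists together contain at least n²/1600 − n peaks.

Each gap is incident with at most one peak. Discard every peak incident with a pure gap or with a gap of length at most n/200000. By Lemma 13 and (7), the number of remaining peaks is at least

n²/1600 − n − 6μ − (n²/5000 + 1008μ) ≥ 4·10⁻⁴n².

Let x be a remaining peak in the list of a, with neighbours u and v. Neither gap incident with x is pure, so u and v have the same colour. Put Q_t = {p₁,…,p_t}. For more than n/200000 values of t, the set Q_t contains u and v, and hence a, but does not contain x. For each such t, the points u,v form a pure gap at a in Q_t. For a fixed t, different peaks give different gaps.

Every empty triangle of Q_t is empty in P. So, by Lemma 13, each Q_t with t ≥ 3 has at most 6μ pure gaps. Summing over t gives

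4·10⁻⁴n² · n/200000 ≤ 6μn.

Thus μ > 3·10⁻¹⁰n², a contradiction. Hence M + n > 10⁻¹⁰n². ∎

## References

1. O. Aichholzer, M. Balko, T. Hackl, J. Kynčl, I. Parada, M. Scheucher, P. Valtr, B. Vogtenhuber. A superlinear lower bound on the number of 5-holes. *J. Combin. Theory Ser. A* 173 (2020). arXiv:1703.05253.
2. O. Aichholzer, R. Fabila-Monroy, D. Flores-Peñaloza, T. Hackl, C. Huemer, J. Urrutia. Empty monochromatic triangles. *Comput. Geom.* 42 (2009).
3. O. Astudillo-Marbán, O. Solé-Pi. There are many 5-holes. arXiv:2603.18484 (2026).
4. I. Bárány, Z. Füredi. Empty simplices in Euclidean space. *Canad. Math. Bull.* 30 (1987).
5. I. Bárány, Gy. Károlyi. Problems and results around the Erdős–Szekeres convex polygon theorem. *JCDCG 2000*, LNCS 2098 (2001).
6. I. Bárány, P. Valtr. Planar point sets with a small number of empty convex polygons. *Studia Sci. Math. Hungar.* 41 (2004).
7. A. García. A note on the number of empty triangles. *Computational Geometry (EGC 2011)*, LNCS 7579 (2012).
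8. H. Harborth. Konvexe Fünfecke in ebenen Punktmengen. *Elem. Math.* 33 (1978).
9. M. J. H. Heule, M. Scheucher. Happy ending: An empty hexagon in every set of 30 points. *TACAS 2024*. arXiv:2403.00737.
10. C. M. Nicolás. Visibility sets, empty pentagons, and sufficient conditions for hexagons. arXiv:2610.23553 (2026).
11. J. Pach, G. Tóth. Monochromatic empty triangles in two-colored point sets. *Discrete Appl. Math.* 161 (2013).
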